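# Distances and Diameters of Simple Polytopes are Hard to Approximate Within an Almost Linear Factor

Claude

*Autonomous unpublished manuscript*

## Abstract

Dorfer recently proved that the flip distance between triangulations of a convex polygon is NP-complete. It follows that shortest paths on simple polytopes are NP-hard to compute. Black and Steiner reached the latter conclusion independently and extended it to the diameter. These results concern exact computation. They leave room for a pivot rule of the simplex method that is always nearly optimal, and for good estimates of the diameter.

We rule out both, unless P = NP. Let $m$ be the number of facets and fix $\varepsilon>0$. It is NP-hard to decide whether two vertices of a simple polytope are joined by a monotone path of length at most $m^{\varepsilon}$ or have distance at least $m^{1-\varepsilon}$. It is $\Pi_2^p$-complete to decide whether a simple polytope has diameter at most $m^{\varepsilon}$ or at least $m^{1-\varepsilon}$. To our knowledge, the best previous inapproximability factor for the diameter was a constant close to $1$, on polytopes that are not simple.

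Our polytopes are towers built by repeated truncation. Every edge of a tower gains very little height, except for edges that encode satisfying assignments. The towers obey the Hirsch bound, so on this class the exponent $1-\varepsilon$ is optimal.

## 1 Introduction

The flip graph of triangulations of a convex polygon is the graph of a simple polytope, the associahedron. In 1982, Culik and Wood [CW82] asked how hard it is to compute distances in this graph, and Dorfer [Dor26] has now shown that the problem is NP-complete. His theorem also bears on linear programming, where a path in the graph of a simple polytope is a sequence of pivots. De Loera, Kafer, and Sanità [DKS22] had asked whether shortest such paths can be found efficiently. By the results of Dorfer and of Black and Steiner [BS26], they cannot unless P = NP.

For the simplex method, a nearly shortest path would serve just as well. On the associahedron such a path is easy to find, since flip distance has a linear-time $2$-approximation [CS10]. We show that the situation for simple polytopes in general is as bad as the Hirsch bound allows.

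**Paths on simple polytopes.** Polytopes are full-dimensional and given by rational linear inequalities. We write $d$ for the dimension and $m$ for the number of facets. A polytope is *simple* if every vertex lies on exactly $d$ facets. Its *graph* consists of its vertices and edges, and *distance* and *diameter* refer to this graph. A path is *$c$-monotone* if the linear function $c$ increases strictly along each of its edges. Throughout, $0<\varepsilon<1/2$ is an arbitrary constant.

**Theorem 1.** *Given a simple polytope with $m$ facets, vertices $s$ and $t$, and a linear function $c$ whose unique maximizer is $t$, it is NP-hard to distinguish the following cases.*

- *There is a $c$-monotone path from $s$ to $t$ of length at most $m^{\varepsilon}$.*
- *Every path from $s$ to $t$, monotone or not, has length at least $m^{1-\varepsilon}$.*

Hence neither shortest paths nor shortest monotone paths can be approximated within a factor $m^{1-\varepsilon}$ unless P = NP.

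In a simple polytope, all paths of length $k$ from a vertex can be enumerated in time $d^k$ times a polynomial. This search cannot be improved substantially, even if we accept a far longer path.

**Theorem 2.** *Replace $m^{\varepsilon}$ in the first case of Theorem 1 by a parameter $k\le m^\varepsilon$. The resulting problem is W[1]-hard. Under the Exponential Time Hypothesis, it cannot be solved in time $f(k)\,\ell^{o(k)}$ for any computable $f$, where $\ell$ is the input length.*

**The diameter.** Our main result concerns the quantity in the Hirsch conjecture. A gap for the diameter is more demanding than a gap for one distance. Whatever makes a path long in a negative instance creates many vertices, and in a positive instance all of these must be close to one another.

**Theorem 3.** *Given a simple polytope with $m$ facets, it is $\Pi_2^p$-complete to distinguish diameter at most $m^{\varepsilon}$ from diameter at least $m^{1-\varepsilon}$.*

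So the diameter cannot be approximated within $m^{1-\varepsilon}$ in polynomial time unless P = NP. An NP oracle does not help unless the polynomial hierarchy collapses.

## 2 Further Related Work and Implications

**Shortest paths.** For polytopes that need not be simple, De Loera, Kafer, and Sanità [DKS22] ruled out approximation factors below $2$. Cardinal and Steiner [CS23] ruled out every constant factor, using perfect matching polytopes. These results concern pairs of vertices at distance two. They rely on degeneracy, since such pairs are easy to recognize in a simple polytope.

Black, Nöbel, and Steiner [BNS25] obtained the factor $m^{1-\varepsilon}$ for monotone *circuit* walks. These may pass through the interior of the polytope, and their result holds already for polygons, where edge paths are trivial to optimize. For edge paths on simple polytopes, the closest results are the exact hardness theorems of [Dor26] and [BS26]. We do not obtain new bounds for the associahedron itself.

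**Diameters.** Frieze and Teng [FT94] proved that computing the diameter is NP-hard, and Sanità [San18] proved strong NP-hardness. Wulf [Wul25] proved $\Pi_2^p$-hardness and ruled out some constant approximation factor larger than $1$. None of these constructions is simple. Kaibel and Pfetsch [KP03] asked about simple polytopes, and Black and Steiner [BS26] showed NP-hardness. Theorem 3 gives simplicity, $\Pi_2^p$-hardness, and an almost linear gap at once.

**Pivot rules.** Call a pivot rule *efficient* if it chooses each pivot in polynomial time. It may inspect the whole linear program, and it may even make pivots that worsen the objective.

**Corollary 4.** *Unless P = NP, no efficient pivot rule solves every nondegenerate linear program with $m$ constraints using at most $m^{1-\varepsilon}$ times the length of a shortest monotone path.*

*Proof.* Run the rule for $m$ steps on the instances of Theorem 1 with $\varepsilon/3$ in place of $\varepsilon$. It reaches $t$ within $m^{1-2\varepsilon/3}$ steps exactly in the first case. ∎

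**The Hirsch bound.** Our polytopes arise from products of simplices by truncating faces. Their dual complexes are therefore stellar subdivisions of joins of simplex boundaries. By Provan and Billera [PB80], such complexes are vertex decomposable, so our polytopes have diameter at most $m-d$. On this class, the number $m-d$ is a trivial $m$-approximation of the diameter and of every nonzero distance. For the same reason, NP-hardness of a factor $m^{1+\delta}$ on any class would imply that P = NP or that the class has superlinear diameter.

**Origin of the tools.** Truncation is a classical operation, and the integral version below is the usual blow-up from toric geometry. Frieze and Teng [FT94], and Black and Steiner with their silos [BS26], cut repeatedly near a vertex to turn a hard distance into a hard diameter. We instead cut repeatedly along the boundary of a facet, in such a way that the hard instance determines which edges escape all cuts.

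## 3 Preliminaries: Truncations, Towers, and Filters

**Truncations.** A polytope $P=\{x\in\mathbb R^d: Ax\le b\}$ is *smooth* if the following hold.

- $A$ and $b$ are integral, and the inequalities define distinct facets.
- At every vertex exactly $d$ inequalities are tight, and their rows have determinant $\pm1$.

Smooth polytopes are simple and have integral vertices. Cubes, standard simplices, and products of smooth polytopes are smooth.

A face $F$ of codimension $r$ lies on exactly $r$ facets, its *defining facets*. Let $I$ be their index set, and suppose $r\ge2$. To *truncate* $F$ is to pass to

$$P'=\Big\{x:\ Ax\le 2b,\quad \sum_{i\in I}A_ix\le 2\sum_{i\in I}b_i-1\Big\}.$$

We keep the names of old facets and suppress the scaling by $2$.

**Lemma 5.** *The polytope $P'$ is smooth and has one new facet. Vertices outside $F$ are kept, together with their facets and the edges among them. Each vertex $v$ of $F$ is replaced by $r$ pairwise adjacent children $v^i$, $i\in I$, with these properties.*

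- *The child $v^i$ lies on the new facet and on all facets through $v$ except facet $i$.*
- *It inherits the edge that leaves facet $i$ at $v$.*
- *It is adjacent to $w^i$ for every edge $vw$ of $F$.*

*There are no other edges. A sequence of $N$ truncations takes time polynomial in $N$ and the size of $P$.*

*Proof.* At a vertex of $2P$, all slacks are even integers. The new inequality requires the slacks indexed by $I$ to have sum at least $1$. It is therefore violated by the vertices of $F$ and strictly satisfied by all other vertices. The new vertices lie on the edges with exactly one end in $F$. There are $r$ such edges at each vertex of $F$, one leaving each defining facet. This gives the incidences. Since $r\geq 2$, every old facet keeps a vertex.

The tight rows at $v^i$ arise from those at $v$ by adding other rows to row $i$, so the determinant is unchanged. The listed pairs share $d-1$ facets and are thus adjacent. They give each child $(r-1)+1+(d-r)=d$ neighbors, so the list is complete. Finally, one truncation multiplies the largest absolute entry of $(A,b)$ by at most $2d+1$. ∎

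We say that the truncation *hits* the vertices of $F$. A kept vertex is its own parent, and *ancestors* are obtained by taking parents zero or more times. By Lemma 5, adjacent vertices have equal or adjacent parents.

We also allow $F$ to be a facet. Then the polytope stays the same, and we say that the step *renews* $F$ and hits its vertices.

**Towers.** Let $Q_0$ be smooth. A *schedule* is a sequence $F_1,\dots,F_N$, where $F_\tau$ is a nonempty proper face of $Q_{\tau-1}$, and $Q_\tau$ is obtained by truncating or renewing $F_\tau$. Only the combinatorial types of $Q_1,\ldots,Q_N$ matter. Put $F_0=Q_0$ and $F_{N+1}=Q_N$.

To build the *tower* of the schedule, start with the prism $Q_0\times[0,1]$. Call its lower facet the *floor* and its upper facet the *roof*. In step $\tau$, truncate the copy of $F_\tau$ in the roof. This copy has codimension at least two in the tower, even when $F_\tau$ is a facet of $Q_{\tau-1}$. After the step, the roof has the combinatorial type of $Q_\tau$. When a facet is renewed, the new facet of the tower takes over its role along the roof.

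**Lemma 6.** *The tower is smooth and has $N+2$ more facets than $Q_0$. Its vertices are the pairs $(v,\tau)$, where $0\le\tau\le N+1$ and $v$ is a vertex of $F_\tau$. We call $\tau$ the level. There are two kinds of edges.*

- *Horizontal edges join $(v,\tau)$ and $(w,\tau)$ whenever $vw$ is an edge of $F_\tau$.*
- *Every $(v,\tau)$ with $\tau\ge1$ has exactly one neighbor on a smaller level. This lower neighbor is $(u,\sigma)$, where $\sigma<\tau$ is the last step that hit an ancestor of $v$, and $u$ is that ancestor. If there is no such step, it is $(v,0)$.*

*Proof.* We use induction on $N$. The case $N=0$ describes the prism. Suppose $F_N$ has $r\ge1$ defining facets in $Q_{N-1}$. Its copy in the roof has $r+1$ defining facets, one of which is the roof.

By Lemma 5, each vertex $v$ of the copy is replaced by $r+1$ pairwise adjacent children. Exactly one of them is off the roof, and we name it $(v,N)$. It inherits the edge from $v$ to its lower neighbor. The vertices $(v,N)$ together form a copy of the graph of $F_N$.

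The other $r$ children remain on the roof, where they are the children of $v$ in $Q_N$. At each of them, the edge leaving the roof ends in $(v,N)$. Nothing else changes. ∎

One may picture an elevator shaft above each vertex. The elevator stops at level $\tau$ exactly when $F_\tau$ contains that vertex, and a passenger who steps out there can walk within $F_\tau$. A *step down* is a move to the lower neighbor.

**Filters.** Let $\Pi$ be smooth, and let $E_1,\dots,E_p$ be nonempty proper faces of $\Pi$, which we call *forbidden*. A vertex of $\Pi$ is *admissible* if it lies in no forbidden face.

Start with $\Pi\times[0,1]$, denote its last coordinate by $\kappa$, and write $\underline v=(v,0)$ and $\overline v=(v,1)$. For $j=1,\dots,p$, consider the upper facet $\kappa=1$ and the facets coming from the defining facets of $E_j$. If these have a common point in the current polytope, truncate their intersection. This condition can be checked by linear programming.

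The result is the *filter* $\Phi$. Its new facets are the *test facets*, and its facet $\kappa=0$ is the *lobby*.

**Lemma 7.** *The lobby is a copy of $\Pi$, and every vertex of $\Phi$ is within distance $p+1$ of it. The vertices that lie neither on the lobby nor on a test facet are exactly the vertices $\overline v$ with $v$ admissible. Such a vertex is never hit, and it is adjacent to $\underline v$.*

*Proof.* The filter is a tower over $\Pi$ with at most $p$ steps, and the lobby is its floor. So the first claim follows from Lemma 6.

If $v$ is admissible, then $\overline v$ is never hit and keeps its edge to $\underline v$. Otherwise, $\overline v$ is hit at the first $j$ with $v\in E_j$, and all its children lie on the new test facet. A test facet is never a defining facet of a later truncation. By Lemma 5, all further descendants remain on it. ∎

**Slow schedules.** Suppose that $Q$ is obtained from $Q_0$ by truncations, and that some facets of $Q$ are *marked*. A vertex of $Q$ is *clean* if it lies on no marked facet. A schedule is *$R$-slow* if it consists of two parts:

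- a *preamble*, which lists the truncations leading from $Q_0$ to $Q$;
- $R$ *rounds*, each of which renews every marked facet and possibly other facets of $Q$.

Every level after the preamble belongs to one of the rounds $1,\dots,R$, except for the roof, which we assign to round $R+1$. On all these levels, the first entry of a vertex $(v,\tau)$ is a vertex of $Q$. An edge between two such vertices either preserves $v$ or moves it along an edge of $Q$.

**Lemma 8.** *Let $v$ be a vertex of $Q$ such that no clean vertex is within distance $R-1$ of $v$ in $Q$. In the tower of an $R$-slow schedule, the roof vertex $(v,N+1)$ has distance more than $R$ from the floor.*

*Proof.* Let $z_0,z_1,\dots$ be a path starting at $(v,N+1)$. We show that, for $j\le R$, the vertex $z_j$ lies in a round numbered at least $R+1-j$, and its first entry is within distance $j$ of $v$. This holds for $j=0$.

Suppose it holds for some $j<R$. Then $z_j=(w,\tau)$ lies in a round $r\ge2$, and $w$ is not clean. Some marked facet contains $w$, and this facet was renewed in round $r-1$. So the lower neighbor of $z_j$ lies in round $r-1$ or $r$. All other neighbors have level at least $\tau$. The claim follows for $j+1$. In particular, none of $z_0,\dots,z_R$ is on the floor. ∎

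## 4 Outline of the Proof

Both reductions build the tower of a slow schedule. The instance determines which vertices are clean, while the number $R$ of rounds is ours to choose. Each round adds only polynomially many facets, so a large power of the instance size is an affordable value for $R$.

For distances, we reduce from Multicolored Clique. The input is a graph with $k\geq2$ color classes of $n$ vertices each, and the question is whether some clique meets every class. This problem is NP-hard and W[1]-hard. Under the Exponential Time Hypothesis it has no $f(k)(kn)^{o(k)}$ algorithm [CFK+15]. In Section 5, each clique becomes a single edge from the floor to the roof.

**Proposition 9.** *Given such a graph and an integer $R\ge1$, one can construct the following in time polynomial in $kn$ and $R$: a smooth polytope with $R\le m=O(k^2n^2R)$ facets, vertices $s,t$, and a linear function $c$ with unique maximizer $t$. If there is a multicolored clique, then there is a $c$-monotone path of length $2k+2$ from $s$ to $t$. Otherwise, the distance from $s$ to $t$ exceeds $R$.*

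For diameters, we reduce from the $\Pi_2^p$-complete problem of evaluating

$$\forall u\in\{0,1\}^a\ \exists x\in\{0,1\}^b:\ \varphi(u,x),$$

where $\varphi$ is a 3-CNF formula with $p$ clauses [Sto76, Wra76]. Put $L=a+b+p$. Section 6 adds two ingredients to the construction. *Express facets* let a walker who has found a clean vertex leave the tower from any height in $O(\log R)$ steps. *Locks* make it expensive to change a universal variable. Sections 7 and 8 then prove the two bounds below.

**Proposition 10.** *Given such a formula and $R=2^K$ with $K\ge1$, one can construct a smooth polytope with $R\le m=O(LR)$ facets in time polynomial in $L$ and $R$. If the formula is true, the diameter is $O(LK)$. Otherwise, the diameter exceeds $R$.*

*Proof of Theorems 1 and 2.* Apply Proposition 9 with $R=(kn)^\alpha$, where $\alpha$ is a sufficiently large integer depending only on $\varepsilon$. Then $m\le R^{1+\varepsilon}$ and $2k+2\le R^\varepsilon$. Consequently,

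$$2k+2\le m^{\varepsilon}\qquad\text{and}\qquad R\ge m^{1/(1+\varepsilon)}\ge m^{1-\varepsilon}.$$

The running time is a polynomial whose degree is independent of $k$, and the new parameter is $2k+2$. Both theorems follow. ∎

*Proof of Theorem 3.* For containment in $\Pi_2^p$, the first case says that for all pairs of feasible bases there is a connecting sequence of at most $m^\varepsilon$ pivots. Such a sequence can be checked in polynomial time.

For hardness, assume $L\geq2$ and apply Proposition 10 with $R$ the least power of two that is at least $L^\alpha$. For sufficiently large $\alpha=\alpha(\varepsilon)$, we have $m\le R^{1+\varepsilon}$, and the bound $O(L\log R)$ is at most $R^\varepsilon$. So the diameter is at most $m^\varepsilon$ for a true formula and exceeds $m^{1-\varepsilon}$ for a false one. ∎

## 5 Hardness of Approximating Distances

We prove Proposition 9.

**The reduction.** Let $\Sigma\subset\mathbb R^{n+1}$ be the simplex with vertices $e_0=0,e_1,\dots,e_{n+1}$, and put $\Pi=\Sigma^k$. We identify the vertices of $\Pi$ with tuples in $\{0,\dots,n+1\}^k$. An entry in $\{1,\dots,n\}$ selects a vertex from the corresponding color class. We forbid two kinds of faces:

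- those obtained by fixing one entry to $0$ or to $n+1$;
- those obtained by fixing two entries to a nonadjacent pair of graph vertices.

There are $O(k^2n^2)$ forbidden faces, and the admissible tuples are exactly the multicolored cliques.

Let $Q_0=\Pi\times[0,1]$, and let $Q$ be the filter. Mark the lobby and all test facets. Take the $R$-slow schedule that renews each marked facet exactly once per round and renews nothing else. Its tower has the required number of facets.

Write $o=(0,\dots,0)$ and $\omega=(n+1,\dots,n+1)$, and set

$$s=(\overline o,0),\qquad t=(\underline\omega,N+1).$$

Note that $\overline o$ is a vertex of $Q_0$, so $s$ is a vertex of the floor.

**The objective.** Write points of the tower as $(z,\kappa,h)$, where $z$ holds the coordinates of $\Pi$ and $h$ is the height. Let $\gamma(z)$ be the sum, over the $k$ factors, of the linear function with values $1$ at $e_1,\dots,e_n$ and $2$ at $e_{n+1}$. Its unique maximizer on $\Pi$ is $\omega$. Define

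$$c(z,\kappa,h)=\gamma(z)-\kappa+(R+1)h.$$

The facets through $t$ are the roof, the last copy of the lobby, and the facets coming from those of $\Pi$ through $\omega$. The roof has outer normal $(0,0,1)$. The lobby initially has outer normal $(0,-1,0)$, and each renewal adds the normal of the roof. Its last copy therefore has normal $(0,-1,R)$. Since

$$c=(\gamma,0,0)+(0,-1,R)+(0,0,1),$$

the vector $c$ lies in the interior of the normal cone at $t$. Hence $t$ is its unique maximizer.

**Negative instances.** If there is no clique, Lemma 7 shows that $Q$ has no clean vertex. By Lemma 8, the distance from $t$ to the floor, and hence to $s$, exceeds $R$.

**Positive instances.** Let $x$ be a clique. Then $\overline x$ is clean and is never hit, either in the preamble or in a round. Consider the following path.

1. On the floor, go from $(\overline o,0)$ to $(\overline x,0)$, changing one entry at a time.
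2. Take the edge from $(\overline x,0)$ to $(\overline x,N+1)$, which exists by Lemma 6.
3. On the roof, take the edge to $(\underline x,N+1)$, which exists by Lemma 7.
4. Within the lobby on the roof, go to $(\underline\omega,N+1)$, changing one entry at a time.

Its length is $2k+2$. Each of its vertices lies on all facets of $\Pi$ through its tuple, so its $z$-coordinates are that vertex of $\Pi$, up to the common scaling.

In parts 1 and 4, the other two tight facets fix $\kappa$ and $h$, while $\gamma$ increases at every step. In part 2, only $h$ changes, and it increases. In part 3, only $\kappa$ changes, and it decreases because the edge leaves the upper facet of the filter. Thus the path is $c$-monotone. ∎

## 6 The Construction for the Diameter

Fix a formula and $R=2^K$ as in Proposition 10. We may assume that no clause contains a variable twice.

**The lock.** Start with a three-dimensional cube. Name its top facet $T$ and its bottom facet $B_1$. Name the two pairs of opposite side facets $A_0,A_1$ and $Z,Z'$. Truncate the edge $B_1\cap A_0$, and call the new facet $B_0$.

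For $\beta\in\{0,1\}$, the edge $Z\cap A_\beta$ now joins a vertex of $T$ to a vertex of $B_\beta$. Call these two edges *posts*. Truncating a post creates a quadrilateral facet with one edge on $T$ and one on $B_\beta$. Its other two edges are the new posts.

Perform $K+1$ passes, each truncating all posts present at the start of the pass. The resulting polytope $U$ is the *lock*. For each $\beta$, it contains a *ladder* of $2R$ posts between $T$ and $B_\beta$. Consecutive posts of a ladder are joined by an edge at each end.

**Lemma 11.** *The lock is obtained by $4R-1$ truncations, of which at most $K+2$ hit the ancestors of any one vertex. Moreover:*

1. *Every vertex is equal or adjacent to a vertex that is not on $T$ and lies on exactly one of $B_0,B_1$.*
2. *For each $\beta$, there is a vertex $r_\beta$ such that all vertices within distance $R-1$ of $r_\beta$ lie on $T$ or on $B_\beta$.*

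*Proof.* There are $1+2(2^{K+1}-1)$ truncations. The ancestors of a vertex are hit at most once by the first truncation and at most once in each pass.

The posts and the two edges $Z'\cap A_0$ and $Z'\cap A_1$ each have one end on $T$ and one end as required in item 1. The only remaining vertices are the two ends of $B_0\cap B_1$. Following the edge $B_0\cap Z$ or $B_0\cap Z'$ from them leads to a vertex as required. This proves item 1.

For item 2, let $r_\beta$ be an end of the $R$-th post of ladder $\beta$. An end of an inner post has its three neighbors on the same post and the two adjacent posts. So $R-1$ steps do not leave the ladder. ∎

**Variables and clauses.** Put $\Pi=U^a\times[0,1]^b$, with one lock per universal variable and one interval per existential variable. To each literal we assign the facet of $\Pi$ on which it is false.

| Literal | Facet |
|---|---|
| $u_i$ | $B_0$ in lock $i$ |
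| $\neg u_i$ | $B_1$ in lock $i$ |
| $x_j$ | $x_j=0$ |
| $\neg x_j$ | $x_j=1$ |

For each clause, forbid the intersection of the facets of its literals. Let $\Phi$ be the resulting filter.

**Express facets.** Put

$$Q=\Phi\times[0,1]^{K+1},$$

with coordinates $y_0,\dots,y_K$ on the second factor. The *express facet* $G_k$ is given by $y_k=0$. Express facets are not marked. We mark the facets of $Q$ that come from the lobby, from the test facets, and from the facet $T$ of each lock. There are at most $p+a+1$ marked facets.

By Lemma 7, a vertex $(w,y)$ of $Q$ is clean exactly when $w=\overline v$ for an admissible vertex $v$ of $\Pi$ none of whose lock components lies on $T$.

**The schedule.** Let $Q_0$ be the cube of dimension $3a+b+K+2$. The preamble first builds the $a$ locks in their respective factors and then builds the filter. It leads from $Q_0$ to $Q$.

In round $r$, for $1\le r\le R$, first renew all marked facets. Then renew the facets $G_k$ with $2^k\mid r$, in order of decreasing $k$. In particular, every round ends with $G_0$.

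Let $P$ be the tower of this $R$-slow schedule. The preamble has at most $4aR+p$ steps. The rounds have at most $R(p+a+1)+2R$ steps in total, and at least $R$. By Lemmas 5 and 6, the polytope $P$ is smooth, has $R\le m=O(LR)$ facets, and can be constructed in polynomial time.

## 7 An Upper Bound on the Diameter

Assume that the quantified formula is true. We show that every vertex of $P$ is within distance $O(LK)$ of the floor. We first treat the preamble and the filter separately.

**Lemma 12.** *Every vertex on a level of the preamble reaches the floor in at most $a(K+2)+p$ steps down.*

*Proof.* By Lemma 6, the levels visited are steps that hit the ancestors of one vertex of $Q$. By Lemma 11, each lock contributes at most $K+2$ such steps. The filter contributes at most $p$. ∎

**Lemma 13.** *From every vertex of $\Phi$, at most $L+2$ steps in $\Phi$ lead to a vertex $w^*$ such that $(w^*,y)$ is clean for every vertex $y$ of $[0,1]^{K+1}$.*

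*Proof.* By Lemma 7, we reach the lobby in at most $p+1$ steps. The lobby is a copy of $\Pi$. By Lemma 11, at most one further step per lock brings each lock component off $T$ and onto exactly one facet $B_{u_i}$. This defines an assignment $u$.

Choose $x$ with $\varphi(u,x)$ true, and set the interval components to $x$ in at most $b$ steps. The resulting vertex $v$ of $\Pi$ is admissible, since each clause has a literal whose facet does not contain $v$. One more step leads from $\underline v$ to $w^*=\overline v$. ∎

Now start at any vertex $((w,y),\tau)$ in a round or on the roof. We describe a walk that reaches a level of the preamble or the floor. We call this *leaving the rounds*, and we stop as soon as it happens.

**Reaching an express facet.** The face $F_\tau$ is a marked facet, an express facet, or all of $Q$. In each case, changing a coordinate $y_k$ from $1$ to $0$ stays within $F_\tau$. So at most $K+1$ horizontal steps make $y=0$.

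The first entry of our vertex now lies on $G_0$, and every round ends by renewing $G_0$. We step down until we are on a level that renews $G_0$. This takes at most as many steps as there are levels in one round, that is, $O(L+K)$.

**Finding a clean vertex.** The face available on this level is $G_0$, which contains $\Phi\times\{0\}$. By Lemma 13, at most $L+2$ horizontal steps take us to $(w^*,0)$. From now on, marked facets no longer interrupt our descent.

**The descent.** Say that we are in *state $k$* if our level renews $G_k$ and our first entry is $(w^*,y)$ with

$$y_0=\dots=y_{k-1}=1,\qquad y_k=\dots=y_K=0.$$

We are currently in state $0$. In state $k$, the only facets that are renewed in the rounds and contain our first entry are $G_k,\dots,G_K$. Let $r$ be the current round, so that $2^k\mid r$. There are three cases.

- If $2^{k+1}\mid r$, then the preceding level renews $G_{k+1}$. We reach it in one step down.
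- If $r=2^k$, then no earlier step renews any of $G_k,\dots,G_K$. One step down leaves the rounds.
- Otherwise, $r-2^k$ is a positive multiple of $2^{k+1}$. The rounds strictly between $r-2^k$ and $r$ renew none of $G_k,\dots,G_K$. One step down reaches the renewal of $G_k$ in round $r-2^k$, and a second reaches the renewal of $G_{k+1}$.

In the first and third cases, one horizontal step within $G_{k+1}$ sets $y_k=1$ and puts us in state $k+1$. In state $K$ we must have $r=R=2^K$, so the second case applies. The descent therefore leaves the rounds after at most $3K+1$ steps.

Together with Lemma 12, this shows that every vertex of $P$ is within distance $O(LK)$ of the floor. The floor is a cube of diameter $3a+b+K+2$. Hence $P$ has diameter $O(LK)$.

## 8 A Lower Bound on the Diameter

Assume that the quantified formula is false. Fix an assignment $u^*$ such that $\varphi(u^*,x)$ is false for every $x$. Let

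$$v^*=(r_{u_1^*},\dots,r_{u_a^*},0,\dots,0)$$

be the vertex of $\Pi$ whose lock components are given by Lemma 11.

**Lemma 14.** *No clean vertex of $Q$ is within distance $R-1$ of $(\underline{v^*},0)$ in $Q$.*

*Proof.* Suppose that $(\overline v,y)$ is such a clean vertex, and take a path of length at most $R-1$ to it. Project the path to $\Phi$. Then replace each vertex by its ancestor in $\Pi\times[0,1]$, and project to $\Pi$. Each of these maps sends adjacent vertices to equal or adjacent vertices. Neither $\underline{v^*}$ nor $\overline v$ is hit while building the filter, so we obtain a walk of length at most $R-1$ from $v^*$ to $v$.

The $i$-th lock component of $v$ is thus within distance $R-1$ of $r_{u_i^*}$. It is not on $T$, because $(\overline v,y)$ is clean. By Lemma 11, it lies on $B_{u_i^*}$.

Let $x$ be given by the interval components of $v$. Some clause is false under $(u^*,x)$, and $v$ lies on the facets of all its literals. So $v$ lies in a forbidden face. This contradicts the admissibility of $v$. ∎

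By Lemmas 8 and 14, the roof vertex with first entry $(\underline{v^*},0)$ has distance more than $R$ from the floor. The diameter of $P$ therefore exceeds $R$. This completes the proof of Proposition 10, and with it the proof of Theorem 3. ∎
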